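\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Strong}{Strong}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
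\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\alg}[1]{\lVert #1\rVert_{\mathrm{alg}}}
\newcommand{\mass}[1]{\lVert #1\rVert_{\mathrm{mass}}}

\begin{document}

\title{Volumes of algebraic cycles on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\selectlanguage{french}
\begin{abstract}
Sur une vari\'et\'e ab\'elienne CM de dimension $m$, toute classe de Hodge de dimension $k$ est repr\'esent\'ee par un cycle alg\'ebrique dont le volume est minimal \`a un facteur $C_k m^{\gamma_k}$ pr\`es, o\`u $\gamma_k=\log_2\binom{2k}{k}-k$. Cet exposant est optimal. De plus, le groupe de Hodge r\'eel ne d\'etermine pas les c\^ones pseudoeffectifs.
\end{abstract}

\selectlanguage{english}
\begin{abstract}
We prove a sharp quantitative form of the Hodge conjecture for CM abelian varieties. On such a variety of dimension $m$, every Hodge class of dimension $k$ is the class of an algebraic cycle with rational coefficients whose volume is at most $C_k m^{\gamma_k}$ times the least mass of a current in that class. Here $\gamma_k=\log_2\binom{2k}{k}-k$, and $C_k$ depends only on $k$. The exponent is optimal, even for strongly positive classes. This determines, up to constants, how far the conjecture of Harvey, Knapp and Lawson is from being true for these varieties. We also show that the real Hodge group of an abelian variety does not determine its pseudoeffective cones.
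\end{abstract}

\tableofcontents

\section{Introduction}

Let $B=V/\Gamma$ be a complex abelian variety of dimension $m$, and let $1\le k\le m$. We regard $V$ as a real vector space with a complex structure $J$, so that $H_j(B,\RR)=\bigwedge^jV$. Let $\N_k(B)\subset\bigwedge^{2k}V$ be the real span of the classes of $k$-dimensional subvarieties. We consider two closed convex cones in this space (cf.\ \cite[\S1]{DELV}, where they are indexed by codimension).
\begin{enumerate}
\item The \emph{pseudoeffective} cone $\Psef_k(B)$ is the closure of the cone spanned by the subvarieties.
\item The \emph{strongly positive} cone $\Strong_k(B)$ consists of the classes that are sums of complex planes $e_1\wedge Je_1\wedge\dots\wedge e_k\wedge Je_k$.
\end{enumerate}
The first is contained in the second. The following statement goes back to Harvey and Knapp \cite{HK} and to Lawson \cite{Lawson}; it is Conjecture 1.3 in Rempel's paper \cite{Rempel}.

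\begin{conjecture}\label{conj}
The cones $\Psef_k(B)$ and $\Strong_k(B)$ are equal.
\end{conjecture}

Debarre, Ein, Lazarsfeld and Voisin \cite{DELV} proved it for powers of a CM elliptic curve, and in dimension and codimension $2$ for the square of a very general principally polarized abelian variety $A$. Rempel studied the various positive cones on all the powers $A^e$.

The conjecture is a statement about volumes. Fix a real ample class $\omega$, hence a flat K\"ahler metric on $B$, and put $\deg\alpha=\langle\omega^k/k!,\alpha\rangle$. The degree of a subvariety is its volume. There are two natural norms on $\N_k(B)$:
\begin{align*}
\mass\alpha&=\min\Big\{\sum_\nu|\xi_\nu| \;\Big|\; \alpha=\sum_\nu\xi_\nu,\ \ \xi_\nu\in{\textstyle\bigwedge^{2k}}V\text{ decomposable}\Big\},\\
\alg\alpha&=\min\big\{\deg\alpha'+\deg\alpha'' \;\big|\; \alpha=\alpha'-\alpha'',\ \ \alpha',\alpha''\in\Psef_k(B)\big\}.
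\end{align*}
The first is the stable norm, i.e., the least mass of a closed current of class $\alpha$ \cite{Lawson}. The second is the infimum of the volumes $\sum|c_j|\vol(Z_j)$ of the algebraic cycles $\sum c_jZ_j$ of class $\alpha$, where the $c_j$ can be taken rational if $\alpha$ is rational. To see this, move $\alpha'$ and $\alpha''$ slightly into the interior of the cone. By Wirtinger's inequality,
\begin{equation}\label{chain}
\deg\alpha\le\mass\alpha\le\alg\alpha .
\end{equation}
A class is strongly positive if and only if the first inequality is an equality, and pseudoeffective if and only if both are. Put
\[
D_k(B)=\max_{\alpha\in\N_k(B)\smallsetminus0}\frac{\alg\alpha}{\mass\alpha},\qquad
D_k^+(B)=\max_{\alpha\in\Strong_k(B)\smallsetminus0}\frac{\alg\alpha}{\mass\alpha}.
\]
All our estimates hold for every $\omega$, which we omit from the notation. Conjecture \ref{conj} says that $D^+_k(B)=1$.

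\begin{question}\label{question_volume}
How far are algebraic cycles from minimizing volume? In particular, is $D_k(B)$ bounded in terms of the dimension of $B$?
\end{question}

The Hodge conjecture for CM abelian varieties was recently proved by OpenAI \cite{OpenAI} (see Milne's report \cite{Milne}). That theorem gives no bound for $D_k(B)$. In each dimension there are infinitely many isogeny classes, and the cycles come from arithmetic ball quotients that vary with the CM field. Taking that theorem as input, we answer Question \ref{question_volume} for all CM abelian varieties (section \ref{section_exponent}).

\begin{thm}\label{thm_intro1}
Let $1\le k\le m$ and put $\gamma_k=\log_2\binom{2k}{k}-k$.
\begin{enumerate}
\item For every CM abelian variety $B$ of dimension $m$ and every $\alpha\in H_{2k}(B,\RR)$ in the real span of the Hodge classes,
\[\alg\alpha\le 2^{k^2+3k}\,m^{\gamma_k}\,\mass\alpha .\]
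\item There is a CM abelian variety $B$ of dimension $m$ with
\[D_k^+(B)\ge(3k)^{-2k}\,m^{\gamma_k}.\]
\end{enumerate}
\end{thm}

For surfaces the exponent is $\gamma_2=\log_2(3/2)$. Thus Conjecture \ref{conj} fails for each $k\ge2$, by an arbitrarily large factor. On CM abelian varieties it nevertheless holds up to a factor that depends only on the dimensions, and neither on the CM field nor on the polarization.

We in fact determine $D_k(B)$ for each $B$, up to constants depending on $k$. The real points of the Hodge group of a CM abelian variety form a compact torus $T$. Let $S$ be the set of characters of $T$ occurring in the complex vector space $(V,J)$, and let $dt$ be the Haar probability measure. Put
\[
\Lambda_k(B)=\max\Big\{\int_T\Big|\sum_{\chi\in S}c_\chi\chi(t)\Big|^{2k}dt\;\Big|\;\sum_{\chi\in S}|c_\chi|^2=1\Big\}.
\]
This is the $2k$-th power of the $\Lambda(2k)$ constant of $S$ (cf.\ \cite{Rudin}). We prove the following (Theorem \ref{thm_upper} and Proposition \ref{prop_lower}).

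\begin{thm}\label{thm_intro2}
For every CM abelian variety $B$ and $1\le k\le\dim B$,
\[(2k)^{-2k}\Lambda_k(B)\le D_k^+(B)\le D_k(B)\le2^{k^2+3k}\Lambda_k(B).\]
\end{thm}

The varieties $A^e$ of \cite{Rempel} behave more simply: $D_k(A^e)$ is bounded in terms of $k$ alone (Proposition \ref{prop_general}).

One might try to repair Conjecture \ref{conj} by adding further inequalities on forms, for instance those of Hodge--Riemann type. Such conditions involve only $(V,J)$ and the action of the real Hodge group.

\begin{question}
Do these data determine the cones $\Psef_k(B)$?
\end{question}

The answer is negative (section \ref{section_sixfolds}).

\begin{thm}\label{thm_intro3}
There are CM abelian sixfolds $B=V/\Gamma$ and $B'=V'/\Gamma'$, with real Hodge groups $T$ and $T'$, such that some $\CC$-linear isomorphism $V'\to V$ conjugates $T'$ onto $T$, but no such isomorphism maps $\Psef_3(B')$ into $\Psef_3(B)$.
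\end{thm}

Such an isomorphism identifies the real Hodge classes on all powers of $B'$ and $B$, together with their strongly positive, semipositive and weakly positive cones.

The main step in the proofs is an operation that improves a pseudoeffective class. The Hodge classes of dimension $2$ are spanned by monomials $w$ in four eigenvectors of $T$. To each monomial corresponds an obviously pseudoeffective class $q$. Algebraicity only says that $q+\lambda(w+\bar w)$ is pseudoeffective for some unknown $\lambda>0$. From three copies of this class, using homomorphisms and intersections with divisors, we produce a class of the same shape in which $\lambda$ is replaced by
\[\frac{6\lambda+\lambda^3}{5+2\lambda^2}.\]
The iterates converge to $1$, so the arithmetic of the initial cycle disappears (Proposition \ref{prop_four}). The idea of improving an object by combining several copies of it is borrowed from state distillation in quantum information theory \cite{BK,Bravyi}. The rest of the argument has three parts.
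\begin{enumerate}
\item We pass from dimension $2$ to dimension $k$ by composing $k^2$ correspondences. This is a quantitative version of Hazama's reduction of the Hodge conjecture for CM abelian varieties to codimension $2$ \cite{Hazama} (see also \cite{GU,OpenAI}).
\item For the lower bound we average the Khovanskii--Teissier inequality over $T$. Inequalities of Hodge index type were used to separate subvarieties from positive currents by Babaee and Huh \cite{BH}, in their counterexample to Demailly's conjecture on the approximation of currents.
\item The set $S$ lies in a discrete cube. The exponent $\gamma_k$ then comes from the sharp bound for additive energies in \cite{KT,DGIM,Kovac}.
\end{enumerate}

\section{Hodge classes on CM abelian varieties}

\subsection{The Hodge group and its characters}

We recall some standard facts (cf.\ \cite[Ch.~17]{BL} and \cite{Deligne}). Let $h_J(e^{i\theta})=\cos\theta+\sin\theta\cdot J$. The Hodge group $\Hg(B)$ is the smallest algebraic subgroup of $\GL(\Gamma\otimes\QQ)$ whose real points contain the image of $h_J$. Its invariants in $\bigwedge^{2k}V$ form the real span of the Hodge classes. The variety $B$ is \emph{CM} if $\Hg(B)$ is a torus. This torus is then split by a CM field, and $T=\Hg(B)(\RR)$ is a compact connected torus preserving $J$ and $\omega$.

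Let $\QQ^{\mathrm{cm}}\subset\CC$ be the union of the CM fields, let $\GG=\Gal(\QQ^{\mathrm{cm}}/\QQ)$, and let $\iota\in\GG$ be complex conjugation, which is central.

\begin{definition}
A \emph{type} is a locally constant function $f\colon\GG\to\{\pm1\}$ such that $f(\iota\sigma)=-f(\sigma)$ for all $\sigma$. It is \emph{positive} if $f(1)=1$. The group $\GG$ acts on types by $(\tau f)(\sigma)=f(\sigma\tau)$.
\end{definition}

For example, the quadratic character of $\QQ(i)$ is a positive type. We denote it by $f_0$.

Let $B$ be CM. To a character $\chi$ of $\Hg(B)$ attach the function $f\colon\GG\to\ZZ$ defined by $(\sigma\chi)(h_J(z))=z^{f(\sigma)}$. The homomorphism $\chi\mapsto f$ is injective. Indeed, if $f=0$, the common kernel of the conjugates of $\chi$ is defined over $\QQ$ and contains the image of $h_J$. We write $\chi=\chi_f$. If $\chi_f$ occurs in $V_\CC=V\otimes_\RR\CC$, then $f$ is a type. Hence
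\[V_\CC=\bigoplus_fV_f,\qquad\overline{V_f}=V_{-f},\qquad J=if(1)\ \text{ on }V_f .\]
Elements of $V_f$ are called \emph{homogeneous of type $f$}. The decomposition is orthogonal for the Hermitian extension of the metric. We write $V^+$ for the sum of the $V_f$ with $f$ positive, and we identify $S$ with the set of positive types such that $V_f\ne0$.

\begin{prop}\label{prop_types}
\leavevmode
\begin{enumerate}
\item A nonzero exterior product of homogeneous vectors is $T$-invariant if and only if their types have sum zero.
\item If $B$ and $B'$ are CM, then $\Hom(B,B')\otimes\RR$ is the space of real linear maps $V\to V'$ sending each $V_f$ into $V'_f$.
\item If $\Sigma$ is a finite $\GG$-stable set of types, there is a CM abelian variety with $\dim V_f=1$ for $f\in\Sigma$ and $V_f=0$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion follows from the injectivity of $\chi\mapsto f$. For the second, $\Hom(B,B')\otimes\RR$ is the space of $\Hg(B\times B')$-equivariant maps. The projections from this group to $\Hg(B)$ and $\Hg(B')$ are defined over $\QQ$ and compatible with $h_J$, so its eigenspaces are the $V_f\oplus V'_f$.

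For the third, let $E$ be the \'etale $\QQ$-algebra whose Galois set of complex embeddings is $\Sigma$. Since $\iota f=-f\neq f$, it is a CM algebra, and the positive elements of $\Sigma$ form a CM type of $E$. On a corresponding abelian variety, $V_\CC=E\otimes\CC$ is the sum of eigenlines $L_f$, $f\in\Sigma$. We have $\sigma L_f=L_{\sigma f}$, and $J$ acts on this line by $i(\sigma f)(1)=if(\sigma)$. So $L_f$ has type $f$.
\end{proof}

\begin{thm}[{OpenAI \cite{OpenAI}; see \cite[Thm.~2.1]{Milne}}]\label{thm_hodge}
Every rational Hodge class on a complex CM abelian variety is a rational combination of classes of subvarieties. In other words, $\N_k(B)=(\bigwedge^{2k}V)^T$.
\end{thm}

\subsection{Operations on pseudoeffective classes}

We shall need to work with a few eigenlines at a time, without carrying along their Galois conjugates.

\begin{definition}
A \emph{graded space} is a finite-dimensional real vector space $U$ with a decomposition $U_\CC=\bigoplus_fU_f$ indexed by types, such that $\overline{U_f}=U_{-f}$. A \emph{morphism} is a real linear map respecting the decompositions. We let $P_k(U)$ be the set of $\alpha\in\bigwedge^{2k}U$ such that $\varphi_*\alpha\in\Psef_k(B)$ for every CM abelian variety $B=V/\Gamma$ and every morphism $\varphi\colon U\to V$.
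\end{definition}

The set $P_k(U)$ is a closed convex cone. By Proposition \ref{prop_types}, every graded space admits an injective morphism $\varphi$ to some $V$. \emph{It suffices to test the condition on one such $\varphi$.} Indeed, $\varphi$ has a retraction, so any other morphism $U\to V'$ factors through $\varphi$ and an element of $\Hom(B,B')\otimes\RR$. That element is a limit of positive multiples of homomorphisms, so it preserves pseudoeffective classes. In particular $P_k(V)=\Psef_k(B)$.

\begin{nota}
We often omit the sign $\wedge$. Let $v\in U_f$, and let $\ell$ be a linear form on $U_\CC$ vanishing on all $U_g$ with $g\ne f$. We put
\[[v]=-if(1)\,v\wedge\bar v,\qquad\eta_\ell=if(1)\,\ell\wedge\bar\ell .\]
Both are real, $[\bar v]=[v]$, and $\langle\eta_\ell,[v]\rangle=|\ell(v)|^2$. If $v\in V^+$ is a homogeneous unit vector, then $v=(e-iJe)/\sqrt2$ with $e\in V$ a unit vector, and $[v]=e\wedge Je$.
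\end{nota}

\begin{lemma}\label{lemma_operations}
\leavevmode
\begin{enumerate}
\item[(a)] A morphism $U\to U'$ maps $P_k(U)$ into $P_k(U')$.
\item[(b)] $P_k(U)\wedge P_l(U)\subset P_{k+l}(U)$.
\item[(c)] Let $\eta$ be a product of $r$ forms $\eta_\ell$ on $U''$. The \emph{contraction}
\[{\textstyle\bigwedge}(U'\oplus U'')\to{\textstyle\bigwedge}U',\qquad\alpha'\wedge\alpha''\mapsto\langle\eta,\alpha''\rangle\,\alpha',\]
where the pairing is zero unless $\alpha''$ has degree $2r$, maps $P_k(U'\oplus U'')$ into $P_{k-r}(U')$.
\item[(d)] If $v$ is homogeneous, then $[v]\in P_1(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds by definition. For the others we may assume, using embeddings and retractions, that the spaces come from abelian varieties. The exterior product is the Pontryagin product, which gives (b). A form $\eta_\ell$ is a $T$-invariant semipositive $(1,1)$-form, hence a nef real divisor class by the Lefschetz $(1,1)$ theorem. The map in (c) is thus intersection with nef classes on $B'\times B''$, followed by pushforward to $B'$. For (d), we may assume $0\ne v\in V^+$ and complete $v=v_1$ to a homogeneous basis of $V^+$. The fundamental class of $B$ is a positive multiple of $[v_1]\cdots[v_m]$, and we apply (c) to the coordinate forms of $v_2,\dots,v_m$.
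\end{proof}

\section{Pseudoeffective classes}

In this section we make each monomial Hodge class pseudoeffective by adding a term that does not depend on its types. We treat dimension $2$ first (Proposition \ref{prop_four}) and then deduce the general case (Theorem \ref{thm_monomial}).

\begin{nota}
A \emph{relation} of length $2k$ is a family of types $\mathbf f=(f_a)_{a\in X}$ with $|X|=2k\ge 2$ and $\sum f_a=0$. Exactly $k$ of the $f_a$ are positive. Let $U(\mathbf f)$ be the graded space whose complexification has a basis $(x_a,\bar x_a)_{a\in X}$, with $x_a$ of type $f_a$. Put
\[y_a=[x_a],\qquad y_I=\prod_{a\in I}y_a,\qquad w=\prod_{a\in X}x_a .\]
A nonnegative function $p$ on the $k$-element subsets of $X$, extended by zero to the other subsets, is \emph{admissible} for $\mathbf f$ if
\[\sum_Ip_I\,y_I+w+\bar w\in P_k(U(\mathbf f)).\]
\end{nota}

Multiplying one $x_a$ by a complex number $s$ of modulus $1$ defines an automorphism of $U(\mathbf f)$ that fixes every $y_I$. So the condition is unchanged if $w$ is replaced by $sw$; in particular the order of the factors of $w$ is irrelevant. By Lemma \ref{lemma_operations}, a function larger than an admissible one is admissible.

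\subsection{Classes of dimension two}

\begin{prop}\label{prop_four}
The constant function $1$ is admissible for every relation of length $4$.
\end{prop}

\begin{proof}
Let $U=U(\mathbf f)$, with $X=\{1,2,3,4\}$, and put
\[q=\sum_{|I|=2}y_I,\qquad\alpha_\lambda=q+\lambda(w+\bar w).\]

\emph{Step 1: $\alpha_\lambda\in P_2(U)$ for small $\lambda>0$.} Embed $U$ in the space $V$ of a CM abelian variety $B$ of dimension $m$. Complete those of the $x_a,\bar x_a$ that have positive type to a homogeneous basis $v_1,\dots,v_m$ of $V^+$, with coordinate forms $\ell_j$. The class $\omega_0=\sum\eta_{\ell_j}$ is ample, and $\omega_0^{m-2}\cap[B]$ is a positive multiple of $\Omega=\sum_{j<l}[v_j][v_l]$.

This class is interior to $\Psef_2(B)$. Indeed, if $H$ is very ample, every surface in $B$ is a component of a complete intersection of multiples of $H$. So $H^{m-2}$ is interior, and $\omega_0-\varepsilon H$ is nef for small $\varepsilon>0$. By Theorem \ref{thm_hodge} we have $w+\bar w\in\N_2(B)$. Hence $\Omega+\lambda(w+\bar w)$ is pseudoeffective for small $\lambda$, and its projection to $U$ is $\alpha_\lambda$.

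\emph{Step 2: a cubic operation on $P_2(U)$.} Let $U'$ and $U''$ be two copies of $U$, with generators $x'_a$ and $x''_a$. Put $\zeta=e^{2\pi i/3}$ and consider the following vectors of $\CC^2$:
\[u_0=(1,0),\qquad u_r=(1/\sqrt3,\ \zeta^r)\quad(r=1,2,3).\]
Write $u_r=(u'_r,u''_r)$ and define morphisms
\[j_r\colon U\to U'\oplus U'',\qquad j_r(x_a)=u'_rx'_a+u''_rx''_a .\]
These are real maps, so $j_r(\bar x_a)$ involves the conjugate coefficients. Put $d_{rs}=\det(u_r,u_s)$. If $\{r,s,n\}=\{1,2,3\}$, then $d_{0n}=\zeta^n$ and
\[d_{rs}^2=(\zeta^s-\zeta^r)^2/3=-\zeta^{r+s}=-d_{0n}^2 .\]
Consequently
\begin{equation}\label{eq_det}
|d_{rs}|=1\quad\text{and}\quad d_{rs}^2\,\bar d_{r's'}^{\,2}=-1\qquad\text{whenever }\{r,s,r',s'\}=\{0,1,2,3\}.
\end{equation}

For $\alpha\in\bigwedge^4U$, let $F(\alpha)\in\bigwedge^4U'=\bigwedge^4U$ be the coefficient of $y''_1y''_2y''_3y''_4$ in $j_1(\alpha)j_2(\alpha)j_3(\alpha)$. Taking this coefficient is the contraction with the four forms $\eta_\ell$ given by the coordinates of the $x''_a$. So $F$ preserves $P_2(U)$, by Lemma \ref{lemma_operations}.

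\emph{Step 3: computation of $F(\alpha_\lambda)$.} Define a multilinear form $\Phi$ on $\bigwedge^4U_\CC$ by
\[j_0(\beta_0)\,j_1(\beta_1)\,j_2(\beta_2)\,j_3(\beta_3)=\Phi(\beta_0,\beta_1,\beta_2,\beta_3)\prod_ay'_ay''_a .\]
Since $j_0$ is the inclusion of $U'$, we have
\begin{equation}\label{eq_FPhi}
\beta_0\wedge F(\alpha)=\Phi(\beta_0,\alpha,\alpha,\alpha)\,y_1y_2y_3y_4 .
\end{equation}
Put $y_a(r,s)=-if_a(1)\,j_r(x_a)\wedge j_s(\bar x_a)$. Two of the $f_a$ are positive, so $\prod_a(-if_a(1))=1$. It follows that $w\bar w=y_1y_2y_3y_4$, and that
\begin{gather*}
j_r(y_a)=y_a(r,r),\qquad j_r(w)\,j_s(\bar w)=\prod_ay_a(r,s),\\
y_a(r,s)\,y_a(r',s')=d_{rr'}\,\bar d_{ss'}\;y'_ay''_a .
\end{gather*}

Take $\beta_1,\beta_2,\beta_3$ among the elements $y_I$, $w$, $\bar w$, and let $\beta_0$ be a monomial in the $x_a,\bar x_a$. Then $\Phi$ vanishes unless each of the eight letters $x_a,\bar x_a$ occurs in exactly two of the $\beta_r$. In $\beta_1,\beta_2,\beta_3$, the number of occurrences of $x_a$ minus that of $\bar x_a$ is independent of $a$. The same must hold for $\beta_0$, which we may therefore also take among $y_I,w,\bar w$. Three cases remain, and \eqref{eq_det} gives $\Phi=1$ in each of them.
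\begin{enumerate}
\item All four entries are of the form $y_I$. Then $\Phi$ is a product of four factors $|d_{rs}|^2$ with $r\ne s$.
\item The entries in positions $r,s,r',s'$ are $w,\bar w,y_I,y_{X\smallsetminus I}$. Then
\[\Phi=(d_{rr'}\bar d_{sr'})^2(d_{rs'}\bar d_{ss'})^2=\big(d_{rr'}^2\bar d_{ss'}^{\,2}\big)\big(d_{rs'}^2\bar d_{sr'}^{\,2}\big).\]
\item The entries in positions $r,s,r',s'$ are $w,\bar w,w,\bar w$. Then $\Phi=(d_{rr'}\bar d_{ss'})^4$.
\end{enumerate}
We now count. For $\beta_0=y_{12}$, the triples that contribute are the orderings of
\[(y_{12},y_{34},y_{34}),\quad(y_{13},y_{24},y_{34}),\quad(y_{14},y_{23},y_{34}),\quad(w,\bar w,y_{34}).\]
They give $3+6+6+6\lambda^2$, and the other $y_I$ are similar. For $\beta_0=\bar w$, there are $18$ triples formed by $w$ and two complementary $y_I$, and $3$ orderings of $(w,w,\bar w)$. The case $\beta_0=w$ is conjugate. By \eqref{eq_FPhi},
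\[F(\alpha_\lambda)=(15+6\lambda^2)\,q+(18\lambda+3\lambda^3)(w+\bar w).\]

\emph{Step 4: iteration.} Let $\lambda$ be the largest number in $[0,1]$ with $\alpha_\lambda\in P_2(U)$. It is positive by Step 1. By Steps 2 and 3, we have $\alpha_{\lambda'}\in P_2(U)$ for
\[\lambda'=\frac{6\lambda+\lambda^3}{5+2\lambda^2}=\lambda+\frac{\lambda(1-\lambda^2)}{5+2\lambda^2}.\]
If $\lambda<1$, then $\lambda<\lambda'<1$, a contradiction.
\end{proof}

\subsection{Classes of any dimension}

The following lemma describes the composition of two correspondences along a set of eigenlines.

\begin{lemma}\label{lemma_gluing}
Let $X,Y,R$ be disjoint finite sets, with $R$ and $X\cup Y$ nonempty. Let $\mathbf f$ and $\mathbf g$ be relations indexed by $X\cup R$ and $Y\cup R$, such that $g_a=-f_a$ for $a\in R$. If $p$ and $p'$ are admissible for $\mathbf f$ and $\mathbf g$, then
\[p''_{I\cup I'}=\sum_{L\subset R}p_{I\cup L}\;p'_{I'\cup(R\smallsetminus L)}\qquad(I\subset X,\ I'\subset Y)\]
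is admissible for the relation $(\mathbf f|_X,\mathbf g|_Y)$.
\end{lemma}

\begin{proof}
Mark with a prime the elements attached to $\mathbf g$. The product
\[\Big(\sum p_Iy_I+w+\bar w\Big)\Big(\sum p'_{I'}y'_{I'}+w'+\bar w'\Big)\]
lies in the cone $P_\bullet(U(\mathbf f)\oplus U(\mathbf g))$. For $a\in R$, let $U_a$ be the graded subspace generated by $x_a,x'_a$ and their conjugates. The vectors $x_a$ and $\bar x'_a$ have the same type. Let $\ell_a$ take the value $1$ on both and vanish on the other basis vectors. The form $\eta_{\ell_a}$ takes the value $1$ on $y_a$ and on $y'_a$, the value $\pm i$ on $x_ax'_a$, and the value $0$ on $x_a\bar x'_a$.

Contract with the form $\prod_{a\in R}\eta_{\ell_a}$ on $\bigoplus_aU_a$. Only monomials of degree $2$ in every $U_a$ can contribute. A product of one factor $y_I$ or $y'_{I'}$ with one of $w,\bar w,w',\bar w'$ has odd degree in $U_a$, so it gives zero. The terms $y_Iy'_{I'}$ give the coefficients $p''$. The terms $w\bar w'$ and $\bar ww'$ give zero. Finally, $ww'$ gives $s\prod_Xx_a\prod_Yx'_a$ with $|s|=1$, and $\bar w\bar w'$ gives its conjugate. We conclude by Lemma \ref{lemma_operations}(c).
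\end{proof}

\begin{thm}\label{thm_monomial}
The constant function $2^{k^2}$ is admissible for every relation of length $2k$.
\end{thm}

\begin{proof}
Index the relations by $\{1,\dots,2k\}$. Consider first
\[\mathbf f_0=(f_0,\dots,f_0,-f_0,\dots,-f_0).\]
For $a\le k$ and $|s_a|=1$, the vector $x_a+s_a\bar x_{k+a}$ is homogeneous, and
\[[x_a+s_a\bar x_{k+a}]=y_a+y_{k+a}-i\bar s_a\,x_ax_{k+a}+is_a\,\bar x_a\bar x_{k+a}.\]
Average the product of these $k$ classes over the group $\{s_1\cdots s_k=1\}$. A monomial $\prod s_a^{n_a}$ has nonzero average only if all the $n_a$ are equal. The result is therefore $\prod_a(y_a+y_{k+a})+sw+\bar s\bar w$ with $|s|=1$. So the constant $1$ is admissible for $\mathbf f_0$.

Say that two relations $\mathbf f$ and $\mathbf g$ are \emph{adjacent} if they agree outside two positions $a,b$. Then $(-f_a,-f_b,g_a,g_b)$ is a relation, to which Proposition \ref{prop_four} applies. Glue it to $\mathbf f$ along its first two entries. In the sum of Lemma \ref{lemma_gluing} the cardinality of $L$ is prescribed, so there are at most two nonzero terms. Thus, if a constant $M$ is admissible for $\mathbf f$, then $2M$ is admissible for $\mathbf g$.

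It remains to join any relation to $\mathbf f_0$ in $k^2$ steps. Run through the pairs $a\le k<b$ in any order, and each time replace $(f_a,f_b)$ by
\[\big(f_0\max(f_0f_a,f_0f_b),\ f_0\min(f_0f_a,f_0f_b)\big).\]
These are again types, with the same sum. During this process the functions $f_0f_a$ with $a\le k$ can only increase, and the functions $f_0f_b$ with $b>k$ can only decrease. So at the end $f_0f_a\ge f_0f_b$ for all $a\le k<b$. These functions take the values $\pm1$ and have sum zero, so the final relation is $\mathbf f_0$.
\end{proof}

\begin{corol}\label{corol_monomial}
Let $B$ be CM and let $v_1,\dots,v_{2k}\in V_\CC$ be homogeneous vectors whose types have sum zero. Then
\[2^{k^2-1}\sum_{|I|=k}\ \prod_{a\in I}[v_a]\ \pm\ \re(v_1\cdots v_{2k})\ \in\ \Psef_k(B).\]
\end{corol}

\begin{proof}
Apply the morphism $x_1\mapsto\pm v_1$, $x_a\mapsto v_a$ for $a\geq2$.
\end{proof}

\section{Comparison of the norms and of the cones}

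Except in section \ref{section_general}, the variety $B$ is CM. We abbreviate $\Lambda_k(B)$ to $\Lambda$.

\subsection{The upper bound}

\begin{thm}\label{thm_upper}
For every $\alpha\in(\bigwedge^{2k}V)^T$ there is a sum $\beta$ of classes $[v_1]\cdots[v_k]$, with the $v_j$ homogeneous, such that
\[\beta\pm\alpha\in\Psef_k(B)\qquad\text{and}\qquad\deg\beta\le2^{k^2+3k}\Lambda\,\mass\alpha .\]
In particular $D_k(B)\le2^{k^2+3k}\Lambda$.
\end{thm}

\begin{proof}
Let $\pi$ be averaging over $T$. Applying $\pi$ to a decomposition of $\alpha$ that realizes its mass, we see that it suffices to find $\beta$ of degree at most $2^{k^2+3k}\Lambda$ when $\alpha=\pi(e_1\cdots e_{2k})$, with $e_a\in V$ unit vectors. Write $e_a=\sum_fe_{a,f}$ with $e_{a,f}\in V_f$. Since $\alpha$ is real, Proposition \ref{prop_types} gives
\[\alpha=\sum_{f_1+\dots+f_{2k}=0}\re(e_{1,f_1}\cdots e_{2k,f_{2k}}).\]
In each nonzero term, normalize the vectors to length $1$ and apply Corollary \ref{corol_monomial}. A product of $k$ classes $[v]$ with $|v|=1$ has degree at most $1$. Summing, we obtain $\beta$ with $\beta\pm\alpha$ pseudoeffective and
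\begin{equation}\label{eq_beta}
\deg\beta\le2^{k^2-1}\binom{2k}{k}\sum_{f_1+\dots+f_{2k}=0}\ \prod_a|e_{a,f_a}| .
\end{equation}
Put $\phi_a=\sum_{f\in S}|e_{a,f}|\,\chi_f$. Since $e_{a,-f}=\overline{e_{a,f}}$, we have $\|\phi_a\|_{L^2}^2=1/2$. Fix the set $I$ of the $k$ positions at which $f_a$ is positive. The corresponding part of the sum in \eqref{eq_beta} equals
\[\int_T\ \prod_{a\in I}\phi_a\prod_{a\notin I}\bar\phi_a\,dt\ \le\ \prod_a\|\phi_a\|_{L^{2k}}\ \le\ 2^{-k}\Lambda,\]
by H\"older's inequality. Hence $\deg\beta\le2^{k^2-k-1}\binom{2k}{k}^2\Lambda\le2^{k^2+3k}\Lambda$. The last assertion follows from $\alpha=\frac12(\beta+\alpha)-\frac12(\beta-\alpha)$.
\end{proof}

\subsection{The lower bound}

We test algebraic cycles against $(1,1)$-forms that need not be divisor classes.

\begin{lemma}\label{lemma_KT}
Let $h$ be a semipositive $(1,1)$-form on $V$ such that $\int_Tt^*h\,dt\le\omega$. Then $|\langle h^k/k!,\alpha\rangle|\le\alg\alpha$ for all $\alpha\in\N_k(B)$.
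\end{lemma}

\begin{proof}
Let $Z\subset B$ be irreducible of dimension $k$. On a connected compact K\"ahler manifold of dimension $k$, the function $\eta\mapsto(\int\eta^k)^{1/k}$ is concave on the cone of nef $(1,1)$-classes, by the Khovanskii--Teissier inequalities (\cite[\S5]{Demailly}, \cite{Gromov}). Apply this to a resolution of $Z$. The function $\nu(\eta)=(\int_Z\eta^k)^{1/k}$ is then continuous, nondecreasing and concave on the semipositive $(1,1)$-forms on $V$. It is $T$-invariant, because the class of $Z$ is. By Jensen's inequality,
\[\nu(h)=\int_T\nu(t^*h)\,dt\le\nu\Big(\int_Tt^*h\,dt\Big)\le\nu(\omega).\]
Thus $0\le\langle h^k/k!,\alpha\rangle\le\deg\alpha$ when $\alpha$ is the class of $Z$. These inequalities are linear in $\alpha$, so they hold on $\Psef_k(B)$. The lemma follows.
\end{proof}

\begin{prop}\label{prop_lower}
We have $D^+_k(B)\ge(2k)^{-2k}\Lambda$.
\end{prop}

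\begin{proof}
By \eqref{chain} we have $D^+_k(B)\ge1$, so we may assume $\Lambda>(2k)^{2k}$. Choose $\phi=\sum_{f\in S}c_f\chi_f$ realizing $\Lambda$. Expanding $|\phi|^{2k}$ shows that we may take $c_f\ge0$, and that
\begin{equation}\label{eq_energy}
\Lambda=\sum_{f_1+\dots+f_k=g_1+\dots+g_k}c_{f_1}\cdots c_{f_k}\,c_{g_1}\cdots c_{g_k}.
\end{equation}
To sum over the tuples in which two given entries coincide, one replaces two factors of $\phi^k\bar\phi^k$ by $\sum c_f^2\chi_f^{\pm2}$ or by $\sum c_f^2$, and integrates. These functions have modulus at most $1$. Such tuples therefore contribute at most
\[\int_T|\phi|^{2k-2}dt\le\Lambda^{1-1/k}\le\frac{\Lambda}{4k^2}.\]
There are fewer than $2k^2$ pairs of entries. So the tuples with distinct entries contribute at least $\Lambda/2$ to \eqref{eq_energy}.

Distribute the elements of $S$ independently and uniformly among $k$ sets $S_1,\dots,S_k$. A tuple with distinct entries satisfies $f_j,g_j\in S_j$ for all $j$ with probability $k^{-2k}$. Hence, for some partition, the functions $\phi_j=\sum_{f\in S_j}c_f\chi_f$ satisfy
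\[\int_T\prod_{j=1}^k|\phi_j|^2\,dt\ge\frac{\Lambda}{2k^{2k}} .\]

For $f\in S$, choose a unit vector $v_f\in V_f$, and let $z_f$ be the linear form given by the Hermitian product with $v_f$. Put
\[u_j=\sum_{f\in S_j}c_fv_f,\qquad\ell_j=\sum_{f\in S_j}z_f,\qquad\xi=\prod_{j}(-i\,u_j\wedge\bar u_j),\qquad h=\sum_ji\,\ell_j\wedge\bar\ell_j .\]
The $u_j$ are orthogonal vectors of $V^+$, so $\xi$ is a complex plane of degree $\prod|u_j|^2\le k^{-k}$. By Theorem \ref{thm_hodge}, its average $\alpha=\int_Tt\xi\,dt$ lies in $\Strong_k(B)$. In particular $\mass\alpha=\deg\xi\le k^{-k}$.

The average of $h$ is $\sum_fiz_f\wedge\bar z_f\le\omega$. The matrix $(\ell_j(tu_l))_{j,l}$ is diagonal with entries $\phi_j(t)$. Lemma \ref{lemma_KT} now gives
\[\alg\alpha\ge\langle h^k/k!,\alpha\rangle=\int_T\big|\det(\ell_j(tu_l))\big|^2dt\ge\frac{\Lambda}{2k^{2k}} .\]
Thus $D_k^+(B)\ge\Lambda/(2k^k)\ge(2k)^{-2k}\Lambda$.
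\end{proof}

This completes the proof of Theorem \ref{thm_intro2}.

\subsection{The optimal exponent}\label{section_exponent}

For a finite set $S\subset\ZZ^d$, viewed as a set of characters of $(S^1)^d$, define $\Lambda_k(S)$ as in the introduction. By \eqref{eq_energy}, it depends only on the set of solutions in $S$ of
\[f_1+\dots+f_k=g_1+\dots+g_k .\]
Let $E_k(S)$ be the number of these solutions. We use the following result, due to Kane and Tao \cite{KT} for $k=2$, to de Dios Pont, Greenfeld, Ivanisvili and Madrid \cite{DGIM} for small $k$, and to Kova\v c \cite[Cor.~2]{Kovac} in general.

\begin{thm}\label{thm_energy}
For all $k,d\ge1$ and $S\subset\{0,1\}^d$, we have $E_k(S)\le|S|^{k+\gamma_k}$.
\end{thm}

We need a version with weights (compare the extension inequalities of \cite{DGIM}).

\begin{corol}\label{corol_cube}
For every nonempty $S\subset\{0,1\}^d$, we have $\Lambda_k(S)\le|S|^{\gamma_k}$.
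\end{corol}

\begin{proof}
Put $N=|S|$ and $s=(k+\gamma_k)/2k\in[\frac12,1]$. Take nonnegative coefficients realizing $\Lambda_k(S)$. Number the characters so that $c_1\ge\dots\ge c_N$, and put $c_{N+1}=0$. By Theorem \ref{thm_energy}, $\|\chi_1+\dots+\chi_j\|_{L^{2k}}\le j^s$. Summation by parts and the Cauchy--Schwarz inequality give
\[\Big\|\sum_jc_j\chi_j\Big\|_{L^{2k}}\le\sum_j(c_j-c_{j+1})j^s\le\sum_jc_j\,j^{s-1}\le N^{s-1/2}(1+\log N)^{1/2}.\]
So $\Lambda_k(S)\le N^{\gamma_k}(1+\log N)^k$. Apply this to $S^n\subset\{0,1\}^{dn}$, use $\Lambda_k(S^n)\ge\Lambda_k(S)^n$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_intro1}]
The types of $B$ factor through a finite quotient $G$ of $\GG$. The map $f\mapsto(f+1)/2$ embeds $S$ in $\{0,1\}^G$ and preserves the solutions of the equation above. Since $|S|\le m$, Corollary \ref{corol_cube} gives $\Lambda_k(B)\le m^{\gamma_k}$. The first assertion now follows from Theorem \ref{thm_upper}.

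For the second, choose $r$ with $2^r\le m<2^{r+1}$, and a CM field $K\subset\CC$ of degree $2(r+1)$. Let $\Sigma$ be the set of all types $f$ such that $f(\sigma)$ depends only on $\sigma^{-1}|_K$. It is $\GG$-stable. An element of $\Sigma$ amounts to a choice of sign for each of the $r+1$ pairs of conjugate embeddings of $K$. So the positive elements form a full cube $\{\pm1\}^r$.

Proposition \ref{prop_types} gives a CM abelian variety of dimension $2^r$ with these types. Let $B$ be its product with $m-2^r$ CM elliptic curves. We have $E_k(\{\pm1\}^r)=\binom{2k}{k}^r$. Taking equal coefficients on the cube, we get
\[\Lambda_k(B)\ge2^{-rk}\binom{2k}{k}^r=2^{r\gamma_k}\ge2^{-k}m^{\gamma_k}.\]
We conclude by Proposition \ref{prop_lower}, since $2^k(2k)^{2k}\le(3k)^{2k}$.
\end{proof}

\subsection{Two sixfolds with the same real Hodge group}\label{section_sixfolds}

\begin{proof}[Proof of Theorem \ref{thm_intro3}]
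Choose continuous homomorphisms $\rho,\rho'\colon\GG\to\mathfrak S_6$ that are trivial on $\iota$ and have images $\mathfrak S_6$ and $\mathfrak S_{\{1,2,3\}}\times\mathfrak S_{\{4,5,6\}}$. They exist because both groups are Galois groups of totally real fields. Put $\kappa=(1,1,-1,1,-1,-1)$ and define types by
\[f_a(\sigma)=f_0(\sigma)\,\kappa_{\rho(\sigma)(a)},\qquad f'_a(\sigma)=f_0(\sigma)\,\kappa_{\rho'(\sigma)(a)}\qquad(1\le a\le6).\]
Both families have sum zero. If $\sum n_af_a=0$ or $\sum n_af'_a=0$, then $(n_a)$ is orthogonal to all rearrangements of $\kappa$ within the two blocks. This forces $n_1=n_2=n_3$ and $n_4=n_5=n_6$, and then $n_1=n_4$. So in both cases the linear relations are the multiples of $(1,\dots,1)$.

In particular the twelve types $\pm f_a$ are distinct. They form a $\GG$-stable set, since $\tau f_a=f_0(\tau)f_{\rho(\tau)(a)}$. The same holds for the $\pm f'_a$. Proposition \ref{prop_types} gives sixfolds $B$ and $B'$ with $V=U(\mathbf f)$ and $V'=U(\mathbf f')$. In the coordinates $x_a$ and $x'_a$, both $T$ and $T'$ are the group
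\[\{(t_1,\dots,t_6)\in(S^1)^6\mid t_1\cdots t_6=1\}.\]
Since $f_a(1)=f'_a(1)$, the map $x'_a\mapsto x_a$ commutes with the complex structures. It conjugates $T'$ onto $T$.

\emph{A pseudoeffective class on $B'$.} We have $f'_1+f'_2+f'_3=f_0$ and $f'_4+f'_5+f'_6=-f_0$. Glue the relations $(f'_1,f'_2,f'_3,-f_0)$ and $(f'_4,f'_5,f'_6,f_0)$ along their last entries. Proposition \ref{prop_four} and Lemma \ref{lemma_gluing} show that
\[\alpha'=\sum_{\substack{|I|=3\\ I\ne\{1,2,3\},\,\{4,5,6\}}}y'_I+w'+\bar w'\ \in\ \Psef_3(B').\]

\emph{An inequality on $B$.} Every element of $\N_3(B)$ has the form $\sum_{|I|=3}p_Iy_I+bw+\bar b\bar w$. We claim that on $\Psef_3(B)$,
\begin{equation}\label{eq_galois}
2|b|\le p_I+p_{I^c}\qquad\text{for every }I.
\end{equation}
It suffices to treat the class of an irreducible threefold. Let $\mu\colon Z\to B$ be a projective resolution of it, and let $H$ be an ample divisor on $Z$. Let $z_a$ be the coordinate form of $x_a$. The classes
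\[\zeta_1=\prod_{a\in I}z_a,\qquad\zeta_2=\prod_{a\notin I}\bar z_a\]
in $H^3(B,\CC)$ have the same Hodge type, and they span lines defined over $\QQ^{\mathrm{cm}}$.

Choose $\sigma\in\GG$ with $\rho(\sigma)(I)=\{1,2,4\}$. Then $f_a(\sigma)$ is constant for $a\in I$ and for $a\notin I$. So $\sigma$, acting on the coefficients, sends each of the two lines to a line of Hodge type $(3,0)$ or $(0,3)$. The map $\zeta\mapsto H\cdot\mu^*\zeta$ vanishes on these Hodge types, since $\dim Z=3$. It is defined over $\QQ$, so it also vanishes on $\zeta_1$ and $\zeta_2$.

Thus $\mu^*\zeta_1$ and $\mu^*\zeta_2$ are primitive classes of the same Hodge type. The Hodge--Riemann form is definite on such classes, and the Cauchy--Schwarz inequality gives
\[|b|^2=\Big|\int_Z\mu^*(\zeta_1\bar\zeta_2)\Big|^2\le\Big|\int_Z\mu^*(\zeta_1\bar\zeta_1)\Big|\cdot\Big|\int_Z\mu^*(\zeta_2\bar\zeta_2)\Big|=p_I\,p_{I^c}.\]
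The $p_I$ are nonnegative, being integrals of products of semipositive forms. This proves \eqref{eq_galois}.

Now let $\psi\colon V'\to V$ be any $\CC$-linear isomorphism conjugating $T'$ onto $T$. It maps the twelve eigenlines of $T'$ to those of $T$. So it sends the $y'_a$ to positive multiples of the $y_a$, in some order, and it sends $w'$ to a nonzero multiple of $w$ or $\bar w$. The class $\psi_*\alpha'$ therefore has $b\ne0$ and $p_I=p_{I^c}=0$ for some $I$. By \eqref{eq_galois}, it is not pseudoeffective.
\end{proof}

\begin{rem}
The class $\psi_*\alpha'$ is strongly positive, because $\alpha'$ is. So Conjecture \ref{conj} fails for the sixfold $B$.
\end{rem}

\subsection{The case $A^e$}\label{section_general}

We end with the varieties of \cite{Rempel}. Their Hodge classes are polynomials in divisors, and classical invariant theory gives a bound independent of the dimension.

\begin{prop}\label{prop_general}
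There is a constant $C'_k$ such that $D_k(A^e)\le C'_k$ for every very general principally polarized abelian variety $A$ and every $e$ with $e\dim A\ge k$.
\end{prop}

\begin{proof}
Let $n=\dim A$, $U=H_1(A,\RR)$ and $W=\RR^e$. Then $V=U\otimes W$ and $\N_k(A^e)=(\bigwedge^{2k}V)^{\Sp(U)}$. The metric of $\omega$ is the tensor product of the metric of the polarization of $A$ with a Euclidean metric on $W$ (see \cite[\S\S2.3, 3.1]{Rempel}). Choose an orthonormal basis $(e_s,Je_s)_{s\le n}$ of $U$ and put
\[\epsilon=\sum_s(e_s\otimes Je_s-Je_s\otimes e_s).\]
The image $\delta(u,u')$ of $\epsilon\otimes u\otimes u'$ in $\bigwedge^2V$ is symmetric and bilinear in $u,u'\in W$. The class $\delta(u,u)$ is a pseudoeffective curve class of degree $2n|u|^2$. By polarization, $\alg{\delta(u,u')}\le2n$ for unit vectors $u,u'$. The degree is submultiplicative on strongly positive classes, so a product of $k$ such classes has algebraic norm at most $(2n)^k$.

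By the first fundamental theorem of invariant theory, $(U^{\otimes2k})^{\Sp(U)}$ is spanned by the tensors $\epsilon_\mu$ obtained by placing $\epsilon$ along the pairs of a perfect matching $\mu$ of $\{1,\dots,2k\}$. As in \cite{CS}, the orthogonal projector onto this subspace is
\[\Pi=(2n)^{-k}\sum_{\mu,\nu}c_{\mu\nu}\,(\,\cdot\,,\epsilon_\nu)\,\epsilon_\mu ,\]
where $(c_{\mu\nu})$ is the pseudo-inverse of the Gram matrix of the unit vectors $(2n)^{-k/2}\epsilon_\mu$. The off-diagonal entries of that Gram matrix have absolute value at most $1/(2n)$. So $\sum|c_{\mu\nu}|$, which depends only on $n$ and $k$, is bounded by a constant $C'_k$.

The map $\Pi\otimes1$ on $V^{\otimes2k}$ commutes with permutations, so it induces a projector from $\bigwedge^{2k}V$ onto $\N_k(A^e)$. Contracting two unit vectors of $U\otimes W$ with $\epsilon$ gives a tensor in $W\otimes W$ of trace norm at most $1$. Such a tensor is a convex combination of tensors $u\otimes u'$ with $|u|=|u'|=1$. Hence the projector sends each decomposable unit $2k$-vector to a class of algebraic norm at most $\sum|c_{\mu\nu}|\le C'_k$. Applying it to a decomposition of $\alpha\in\N_k(A^e)$ that realizes the mass, we obtain $\alg\alpha\le C'_k\mass\alpha$.
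\end{proof}

Our proof of the upper bound in Theorem \ref{thm_intro1} isolates eigenlines by means of real endomorphisms. It does not apply, for example, to the Weil classes on a general abelian sixfold of Weil type, and it leaves the following question open.

\begin{question}
Is $D_k(B)$ bounded in terms of $\dim B$ for all complex abelian varieties $B$?
\end{question}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{BH}
F.~Babaee, J.~Huh.
A tropical approach to a generalized Hodge conjecture for positive currents.
\emph{Duke Math. J.}, 166:2749--2813, 2017.

\bibitem{BL}
C.~Birkenhake, H.~Lange.
\emph{Complex Abelian Varieties}, second edition. Grundlehren Math. Wiss. 302, Springer, 2004.

\bibitem{Bravyi}
S.~Bravyi.
Universal quantum computation with the $\nu=5/2$ fractional quantum Hall state.
\emph{Phys. Rev. A}, 73:042313, 2006.

\bibitem{BK}
S.~Bravyi, A.~Kitaev.
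Universal quantum computation with ideal Clifford gates and noisy ancillas.
\emph{Phys. Rev. A}, 71:022316, 2005.

\bibitem{CS}
B.~Collins, P.~\'Sniady.
Integration with respect to the Haar measure on unitary, orthogonal and symplectic group.
\emph{Comm. Math. Phys.}, 264:773--795, 2006.

\bibitem{DELV}
O.~Debarre, L.~Ein, R.~Lazarsfeld, C.~Voisin.
Pseudoeffective and nef classes on abelian varieties.
\emph{Compos. Math.}, 147:1793--1818, 2011.

\bibitem{DGIM}
J.~de Dios Pont, R.~Greenfeld, P.~Ivanisvili, J.~Madrid.
Additive energies on discrete cubes.
\emph{Discrete Anal.}, 2023.

\bibitem{Deligne}
P.~Deligne.
Hodge cycles on abelian varieties (notes by J.~S.~Milne).
In \emph{Hodge Cycles, Motives, and Shimura Varieties}, Lecture Notes in Math. 900, pages 9--100. Springer, 1982.

\bibitem{Demailly}
J.-P.~Demailly.
A numerical criterion for very ample line bundles.
\emph{J. Differential Geom.}, 37:323--374, 1993.

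\bibitem{GU}
Z.~Gao, E.~Ullmo.
Hodge cycles and quadratic relations between holomorphic periods on CM abelian varieties.
\emph{J. Inst. Math. Jussieu}, published online 2025.

\bibitem{Gromov}
M.~Gromov.
Convex sets and K\"ahler manifolds.
In \emph{Advances in Differential Geometry and Topology}, pages 1--38. World Scientific, 1990.

\bibitem{HK}
R.~Harvey, A.~W.~Knapp.
Positive $(p,p)$ forms, Wirtinger's inequality, and currents.
In \emph{Value-Distribution Theory, Part A}, pages 43--62. Dekker, 1974.

\bibitem{Hazama}
F.~Hazama.
On the general Hodge conjecture for abelian varieties of CM-type.
\emph{Publ. Res. Inst. Math. Sci.}, 39:625--655, 2003.

\bibitem{KT}
D.~Kane, T.~Tao.
A bound on partitioning clusters.
\emph{Electron. J. Combin.}, 24, 2017. arXiv:1702.00912.

\bibitem{Kovac}
V.~Kova\v c.
On binomial sums, additive energies, and lazy random walks.
\emph{J. Math. Anal. Appl.}, 528, 2023. arXiv:2206.01591.

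\bibitem{Lawson}
H.~B.~Lawson.
The stable homology of a flat torus.
\emph{Math. Scand.}, 36:49--73, 1975.

\bibitem{Milne}
J.~S.~Milne.
On the Hodge, Tate, and standard conjectures for abelian varieties.
Preprint, 2026. arXiv:2612.32557.

\bibitem{OpenAI}
OpenAI.
The rational Hodge conjecture for CM abelian varieties.
Preprint, 2026. \texttt{github.com/openai/math}.

\bibitem{Rempel}
M.~Rempel.
Cycles positifs dans les vari\'et\'es ab\'eliennes.
arXiv preprint, September 2011.

\bibitem{Rudin}
W.~Rudin.
Trigonometric series with gaps.
\emph{J. Math. Mech.}, 9:203--227, 1960.

\end{thebibliography}

\end{document}
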